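\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\B}{{\mathcal B}}

\begin{document}

\title[]{Hearing a compact simple Lie group --- spectral isolation among all Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bi-invariant metric on a compact simple Lie group is shown to be determined by its Laplace spectrum among all nearby Riemannian metrics. The competing metric need have no symmetry, and need be close only in a H\"{o}lder norm. For groups of rank at least two, such a result was known previously only for left-invariant competitors.

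Four spectral quantities suffice: three heat coefficients and one sum of eigenvalues. The eigenvalue sum is estimated by the method of rotations and tight frames, and it controls the directions in which the bi-invariant Einstein metric fails to be strictly stable.
\end{abstract}

\maketitle

\section{\bf Introduction}

Isospectral Riemannian manifolds need not be isometric, and the counterexamples come even in continuous families. One expects nonetheless that the most symmetric metrics can be recognized from their eigenvalues, at least in comparison with metrics close by. Call a metric \emph{spectrally isolated} if every nearby metric with the same Laplace spectrum is isometric to it. Round spheres have been known since 1980 to be spectrally isolated \cite{T80}. The question for the other symmetric spaces of compact type has been studied mostly under a symmetry assumption on the competing metric.

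We will settle the question for compact simple Lie groups, with no such assumption. If $g_0$ is bi-invariant and $g$ is any smooth metric, we prove that
\[
\lVert g-g_0 \rVert_{C^\alpha} < \e \quad \text{and} \quad \operatorname{spec}(g)=\operatorname{spec}(g_0) \qquad \Longrightarrow \qquad \text{$g$ is isometric to $g_0$.}
\]
Gordon, Schueth and Sutton \cite{GSS10} obtained this conclusion when $g$ belongs to the finite dimensional family of left-invariant metrics. To our knowledge, isolation among all metrics was open for every simple group of rank at least $2$, beginning with $SU(3)$. Section~\ref{results} has the precise statements.

We borrow a tool from the study of plane domains, namely the Method of Rotations and Tight Frames of Laugesen and Siudeja \cite{LS11}. They bound an eigenvalue sum by transplanting the eigenfunctions of a symmetric domain to a linear image of it, and averaging over the symmetry group. We transplant from $(G,g_0)$ to $(G,g)$. The average then extracts the mean linear distortion of $g$, no matter how the distortion varies from point to point.

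\subsection*{Intuition}
A left-invariant metric is obtained from $g_0$ by applying one linear map to the Lie algebra. A general perturbation of $g_0$ consists of linear parts of this kind (one left-invariant and one right-invariant), together with a part that oscillates over the group.

Oscillation produces curvature, which the heat trace detects. From the first three heat coefficients one can compute
\begin{equation} \label{introJ}
J(g) = \int_G \Big( |\Rm|^2 - |\Ric|^2 + \frac{5}{2}(S-S_0)^2 \Big) \, dV_g ,
\end{equation}
where $S$ and $S_0$ are the scalar curvatures of $g$ and $g_0$. This quantity vanishes at $g_0$. The integrand is not a sum of squares, but we will show that every small oscillating perturbation makes $J$ positive, apart from those that merely change coordinates.

Our lower bound on $J$ is proportional to the stability operator of the Einstein metric $g_0$. It gives no information on certain linear perturbations of $SU(m)$ and $Sp(m)$, on which that operator is not positive. Those perturbations split a multiple eigenvalue at first order, and so they lower an eigenvalue sum. Thus an isospectral metric has no direction in which to leave $g_0$.

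\subsection*{Related work}
Local determination by the spectrum, among all metrics, is known for constant curvature. Tanno treated the round spheres, globally in dimensions up to $6$ and locally in all dimensions \cite{T73,T80}. Kuwabara \cite{K80} treated flat metrics, and Sharafutdinov \cite{Sh09} hyperbolic ones. The plan of showing that a combination of heat coefficients has a local minimum at the model metric comes from this line of work. In constant curvature the second variation is a function of a single Laplacian. On a group of higher rank it involves the Weyl tensor too, and it couples the conformal and transverse perturbations.

For Lie groups, the closest result is the theorem of Gordon, Schueth and Sutton mentioned above. It covers non-simple groups as well, which we do not. Their proof takes the trace of a left-invariant Laplacian over an eigenspace of $g_0$, and so is a relative of the tight frame argument. Further results for homogeneous metrics are collected in Section~\ref{literature}.

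We draw also on the stability theory of Einstein metrics. Koiso \cite{Ko80} analyzed symmetric spaces by means of Casimir operators, and found the unstable and neutral directions on $Sp(m)$ and $SU(m)$. Gursky and Viaclovsky \cite{GV15} studied second variations of quadratic curvature functionals.

\section{\bf Assumptions and notation} \label{notation}

Throughout, $G$ is a compact connected Lie group of dimension $n$ whose Lie algebra $\g$ is simple. All metrics are smooth. The bi-invariant metric is unique up to scale, and we take $g_0$ to be $-1/4$ times the Killing form. Its volume element is $dx$ and its total volume is $V$.

\subsection*{Geometric quantities}
Fix an orthonormal basis $e_1,\dots,e_n$ of $\g$, and regard it as a left-invariant frame. Vector fields become $\g$-valued functions, symmetric $2$-tensors become matrix-valued functions, and $g_0$ becomes the identity matrix $I$. We write $Du$ for the array of derivatives of $u$ along the frame, and $h^\circ$ for the trace-free part of a matrix $h$. Repeated indices are summed.

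The numbers $c_{ijk}=\frac{1}{2}\langle [e_i,e_j],e_k \rangle$ are totally antisymmetric, and our normalization says
\begin{equation} \label{cframe}
c_{ijk} \, c_{ijl} = \delta_{kl} .
\end{equation}
The connection and curvature of $g_0$ are
\[
\nabla_{e_i} e_j = c_{ijk} e_k , \qquad R_{ijkl} = c_{ijm} c_{klm} , \qquad \nabla R = 0 .
\]
Our signs are such that $\Ric_{jl}=R_{ijil}$ and $(\nabla_i \nabla_j - \nabla_j \nabla_i) \omega_k = R_{ijkl}\omega_l$. For any metric put
\[
(\Ro h)_{jl} = R_{ijkl} h_{ik} , \qquad \check{R}_{ij} = R_{iabc}R_{jabc} .
\]
At $g_0$ we have from \eqref{cframe} that
\[
\Ric = \check{R} = \Ro I = I , \qquad S = |\Rm|^2 = |\Ric|^2 = n .
\]
The operator $\Ro$ is self-adjoint, and so at $g_0$ it preserves trace-free matrices. The \emph{stability operator} of $g_0$ is
\[
L = \nabla^* \nabla - 2\Ro .
\]
A symmetric $2$-tensor is \emph{TT} if it is trace-free and divergence-free for $g_0$. TT tensors are $L^2$-orthogonal to Hessians of functions, and to pointwise multiples of $g_0$.

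The $L^2$ inner product and norm for $g_0$ are $(\cdot,\cdot)$ and $\lVert \cdot \rVert$. The H\"{o}lder exponent $\alpha \in (0,1)$ is fixed, and the letters $c$ and $C$ denote positive constants depending only on $G$ and $\alpha$.

\subsection*{Eigenvalues}
The Laplacian of a metric $g$ has eigenvalues $0=\lambda_1(g)<\lambda_2(g) \leq \cdots$, repeated according to multiplicity. They determine the heat coefficients \cite{BGM71}
\[
a_0 = \int_G dV_g , \quad a_1 = \frac{1}{6} \int_G S \, dV_g , \quad a_2 = \frac{1}{360} \int_G \big( 5S^2 - 2|\Ric|^2 + 2|\Rm|^2 \big) \, dV_g .
\]
Since $S_0=n$, the functional in \eqref{introJ} equals
\begin{equation} \label{Jheat}
J = 180 a_2 - 30 n a_1 + \frac{5}{2} n^2 a_0 .
\end{equation}

For an irreducible representation $\pi$ of $G$, let $\gamma(\pi)$ be the value of the Casimir operator $-\sum_m \pi(e_m)^2$. The matrix entries of $\pi$ are eigenfunctions of $g_0$ with eigenvalue $\gamma(\pi)$. For the adjoint representation this eigenvalue is $4$. We will use the eigenvalue sum
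\[
\Lambda(g) = \lambda_1(g) + \dots + \lambda_N(g) , \qquad \text{where} \quad N = n + \# \{ j : \lambda_j(g_0) < 4 \} .
\]

\section{\bf Spectral isolation, and an upper bound on an eigenvalue sum} \label{results}

\subsection*{Isolation} Here is the main result.

\begin{theorem} \label{main}
There exists $\e>0$ such that if a metric $g$ on $G$ is isospectral to $g_0$ and $\lVert g-g_0 \rVert_{C^\alpha}<\e$, then $g$ is isometric to $g_0$.
\end{theorem}

\begin{corollary} \label{deform}
Suppose $g_t$, $0 \leq t \leq 1$, is a family of mutually isospectral metrics that starts at the bi-invariant metric $g_0$ and is continuous in $C^\alpha$. Then every $g_t$ is isometric to $g_0$.
\end{corollary}

Both statements are proved in Section~\ref{otherproofs}. They rest on the following inequality, which involves only four spectral quantities.

\begin{theorem} \label{quant}
Assume $G$ has rank at least $2$. There exist $\e,c>0$ such that if $\lVert g-g_0 \rVert_{C^\alpha}<\e$ and
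\[
a_0(g)=a_0(g_0) , \qquad a_1(g)=a_1(g_0) , \qquad \Lambda(g) \geq \Lambda(g_0) ,
\]
then
\[
a_2(g) - a_2(g_0) \geq c \, \lVert \Phi_* g - g_0 \rVert_{H^2}^2
\]
for some diffeomorphism $\Phi$ of $G$.
\end{theorem}
The proof is in Section~\ref{quant_proof}.

\begin{remarks} \rm \

1. The theorems apply to every compact simple group, classical or exceptional, simply connected or not.

\smallskip
2. Closeness in $C^\alpha$ puts no bound on the curvature of $g$.

\smallskip
3. Corollary~\ref{deform} is special to the bi-invariant metric. On classical groups of large rank, Schueth \cite{Sc01} constructed nontrivial isospectral deformations of left-invariant metrics, and these can be taken arbitrarily close to $g_0$.
\end{remarks}

\subsection*{The eigenvalue sum} The next estimate requires no closeness to $g_0$. Given a metric $g$, define a constant matrix $A$ and a function $\sigma$ by
\[
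A = \frac{1}{V} \int_G g^{-1} \, dx , \qquad dV_g = e^{2\sigma} \, dx .
\]

\begin{theorem} \label{sum}
For every metric $g$ on $G$,
\[
\Lambda(g) \leq \frac{\tr A}{n} \, \Lambda(g_0) + 4n \min_{|v|=1} \big\langle (\Ro A^\circ) v , v \big\rangle + \frac{N}{V} \int_G |d\sigma|_g^2 \, dx ,
\]
where $\Ro$ is the curvature operator of $g_0$.
\end{theorem}

Suppose for example that $g$ is left-invariant, with $g(v,v)=|Tv|^2$. Then the last term vanishes and $\tr A = \lVert T^{-1} \rVert_{HS}^2$, so that the first term has the same form as the bound of Laugesen and Siudeja \cite{LS11,LS11b}. The middle term is an improvement: it is negative whenever the trace-free matrix $\Ro A^\circ$ is nonzero. We gain it by averaging over left translations only, on part of one eigenspace.

\section{\bf Open problems} \label{open}

Our results leave the other symmetric spaces untouched.

\begin{conjecture}
Every irreducible symmetric space of compact type is spectrally isolated among all metrics.
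\end{conjecture}

The proof of Lemma~\ref{variation} below uses that the curvature tensor of a simple group acts on $2$-forms as a projection. For a general symmetric space it has several nonzero eigenvalues, and we do not know a good substitute for that lemma.

We also do not know whether Theorem~\ref{main} holds for non-simple groups, or whether the closeness hypothesis can be dropped when the rank is at least $2$.

\section{\bf Consequences of symmetry: tight frames, and Casimir operators} \label{symmetry}

\subsection*{Tight frames}
The adjoint representation is irreducible, so an $\Ad$-invariant symmetric matrix is a multiple of $I$. The following identities are standard consequences.

\begin{lemma} \label{frames} \

(a) Each adjoint orbit is a tight frame:
\[
\frac{1}{V} \int_G \Ad(x)v \otimes \Ad(x)v \, dx = \frac{|v|^2}{n} I , \qquad v \in \g .
\]

(b) Let $u_1,\dots,u_p$ be an $L^2$-orthonormal basis for a space $F$ of smooth functions that is invariant under left translations. Then $\sum_j u_j^2 = p/V$, and the matrix $\sum_j Du_j \otimes Du_j$ is constant on $G$. If $F$ is invariant under right translations also, then
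\[
\sum_j Du_j \otimes Du_j = \frac{\sum_j \lVert Du_j \rVert^2}{nV} \, I .
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{frames}]
The left side of (a) is $\Ad$-invariant and has trace $|v|^2$. The sums in (b) do not depend on the choice of orthonormal basis. A translation that preserves $F$ takes one such basis to another, and hence preserves the sums. A left-invariant tensor has constant components, and a bi-invariant symmetric $2$-tensor is a multiple of $I$. Integrating the traces gives the constants.
\end{proof}

\subsection*{Casimir operators}
Left and right translations act on tensor fields. Let $C_\ell$ and $C_r$ be the Casimir operators of these two actions. They are self-adjoint, and they commute with each other and with every differential operator that is invariant under both actions. On functions, both equal the Laplacian.

\begin{lemma} \label{casimir}
On symmetric $2$-tensors, $L = \frac{1}{2}(C_\ell + C_r) - 2$. On the left-invariant ones, $C_\ell=0$ and $C_r = 8(1-\Ro)$.
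\end{lemma}
\begin{proof}[Proof of Lemma~\ref{casimir}]
Let $b_m=\frac{1}{2}\ad e_m$ and $B_m h = b_m h - h b_m$. Since $\sum b_m^2=-I$ and $\Ro h = -\sum b_m h b_m$, we have $-\sum B_m^2 = 2-2\Ro$. Along $e_m$, the covariant derivative is $e_m+B_m$ and the Lie derivative is $e_m+2B_m$. Hence
\[
\nabla^* \nabla = -\sum (e_m+B_m)^2 , \qquad C_r = -\sum (e_m+2B_m)^2 , \qquad C_\ell = -\sum e_m^2 ,
\]
the last because left translations act on each component separately. The operators $e_m$ and $B_m$ commute, and so $\frac{1}{2}(C_\ell+C_r) = \nabla^*\nabla - \sum B_m^2 = L+2$. For a constant matrix, $C_r=-4\sum B_m^2$.
\end{proof}

Write $\T(\gamma_1,\gamma_2)$ for the space of TT tensors on which $C_\ell=\gamma_1$ and $C_r=\gamma_2$. These spaces are finite dimensional, and every TT tensor has an orthogonal expansion in them.

\begin{lemma} \label{gap}
Assume $G$ has rank at least $2$, so that $n \geq 8$.

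(a) Every nonzero eigenvalue of $C_\ell$ or $C_r$ is at least $5/3$.

(b) On trace-free symmetric matrices, $-1/3 \leq \Ro \leq 4/5$.

(c) If $\gamma_1,\gamma_2>0$ and $\T(\gamma_1,\gamma_2) \neq 0$, then $\max(\gamma_1,\gamma_2) \geq 5/2$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{gap}]
Part (a) can be read from Appendix~\ref{app}.

(b) Let $S_0^2\g$ be the space of trace-free symmetric matrices. On an irreducible component $U$ of it, $\Ro=1-\gamma(U)/8$ by Lemma~\ref{casimir}. The component is nontrivial, so $\gamma(U) \geq 5/3$ and $\Ro \leq 19/24$. Its highest weight is dominated by $2\theta$, where $\theta$ is the highest root. Thus $\gamma(U) \leq 8+8/h^\vee$, the Casimir value of $2\theta$. The dual Coxeter number $h^\vee$ is at least $3$, and so $\Ro \geq -1/3$.

(c) By the Peter--Weyl theorem, the complexified space of trace-free tensors is
\[
\bigoplus_\pi \pi^* \otimes (\pi \otimes S_0^2 \g) ,
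\]
with left translations acting on the first factor and right translations on the second. Consider a component $\pi^* \otimes \pi'$ with $0<\gamma(\pi),\gamma(\pi')<5/2$. The weights of $\pi$ and $\pi'$ are congruent modulo the root lattice. Appendix~\ref{app} shows that then $\pi'=\pi$, and that $\pi$ occurs exactly once in $\pi \otimes S_0^2\g$.

That one copy of $\pi^* \otimes \pi$ can be identified. If $f$ is an eigenfunction with eigenvalue $\lambda$, then Bochner's formula gives
\begin{equation} \label{bochner}
\lVert \nabla^2 f \rVert^2 = \lambda(\lambda-1) \lVert f \rVert^2 .
\end{equation}
So $\lVert (\nabla^2 f)^\circ \rVert^2 = \lambda(\lambda-1-\lambda/n)\lVert f \rVert^2$, which is positive when $\lambda \geq 5/3$. Therefore the copy consists of the tensors $(\nabla^2 f)^\circ$ with $f$ a combination of matrix entries of $\pi$. These are orthogonal to all TT tensors.
\end{proof}

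\section{\bf Proof of Theorem~\ref{sum}} \label{sum_proof}

Let $F_0$ be the sum of the eigenspaces of $g_0$ with eigenvalue less than $4$, and choose an orthonormal basis of eigenfunctions for it. Fix a unit vector $v \in \g$, and let $F_v$ be the span of
\[
w_j(x) = \sqrt{n/V} \, \langle \Ad(x) v , e_j \rangle , \qquad j=1,\dots,n .
\]
The $w_j$ have eigenvalue $4$, and they are orthonormal by Lemma~\ref{frames}(a). Together the two bases give orthonormal eigenfunctions $u_1,\dots,u_N$ whose eigenvalues sum to $\Lambda(g_0)$. Both $F_0$ and $F_v$ are invariant under left translations, and $F_0$ is invariant under right translations too.

Transplant $u_j$ to the trial function $e^{-\sigma}u_j$. These functions are orthonormal in $L^2(dV_g)$, and so the Rayleigh--Poincar\'{e} principle gives
\[
\Lambda(g) \leq \sum_{j=1}^N \int_G |du_j - u_j \, d\sigma|_g^2 \, dx .
\]
By Lemma~\ref{frames}(b) we have $\sum u_j^2=N/V$, and hence $\sum u_j \, du_j=0$. The cross terms therefore cancel. Further, the matrix $M=\sum Du_j \otimes Du_j$ is constant, so that $g^{-1}$ enters only through its average:
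\begin{equation} \label{averaged}
\Lambda(g) \leq V \tr(AM) + \frac{N}{V} \int_G |d\sigma|_g^2 \, dx .
\end{equation}

The space $F_0$ contributes $\frac{\tr A}{n} \big( \Lambda(g_0)-4n \big)$ to $V\tr(AM)$, by Lemma~\ref{frames}(b). For $F_v$ we have $e_i w_j = \sqrt{n/V} \, \langle \Ad(x)[e_i,v],e_j \rangle$, and so the contribution is
\[
n A_{il} \big\langle [e_i,v],[e_l,v] \big\rangle = 4n \big\langle (\Ro A) v , v \big\rangle = 4 \tr A + 4n \big\langle (\Ro A^\circ) v , v \big\rangle .
\]
Substitute into \eqref{averaged}, and minimize over $v$. \qed

\section{\bf Proof of Theorem~\ref{quant}} \label{quant_proof}

We compute the second variation of $J$, and show it is positive on TT and conformal perturbations, apart from a finite dimensional space $\B$. Then we change coordinates so that $g-g_0$ is a perturbation of that type. Finally, Theorem~\ref{sum} shows that its component in $\B$ is negligible.

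\subsection*{The second variation}
Define
\[
q(h) = \frac{1}{2} \, \frac{d^2}{dt^2} J(g_0+th) \Big|_{t=0} .
\]

\begin{lemma} \label{variation}
The metric $g_0$ is a critical point of $J$. If $\tau$ is TT and $f$ is an eigenfunction of $g_0$ with eigenvalue $\lambda$, then
\begin{equation} \label{qsplit}
q(\tau+2fg_0) = q(\tau) - 4(n-4) \big( \Ro \tau , \nabla^2 f \big) + p(\lambda) \lVert f \rVert^2 ,
\end{equation}
where
\begin{equation} \label{pdef}
p(\lambda) = 10 \big( (n-1)\lambda - n \big)^2 - (n-4) \lambda \big( (n-1)\lambda + n-6 \big) .
\end{equation}
Furthermore,
\begin{equation} \label{qTT}
2q(\tau) \geq \big( L\tau , \, (\tfrac{3}{2}L + 2\Ro + 1) \tau \big) .
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{variation}]
Primes will denote first variations at $g_0$. The term $\frac{5}{2}\int (S-n)^2$ is stationary at $g_0$ and contributes $\frac{5}{2}\lVert S' \rVert^2$ to $q$. For a TT variation, $S'=0$.

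Let $Q=|\Rm|^2-|\Ric|^2$. The gradients of $\int |\Rm|^2$ and $\int |\Ric|^2$ at an arbitrary metric $g$ are well known \cite[Chapter 4]{Be87}, \cite{GV15}. They are, respectively,
\begin{gather*}
4\nabla^*\nabla \Ric + 2\nabla^2 S - 4\Ro(\Ric) + 4\Ric^2 - 2\check{R} + \tfrac{1}{2}|\Rm|^2 g , \\
\nabla^*\nabla \Ric + \nabla^2 S - 2\Ro(\Ric) + \tfrac{1}{2} \big( \nabla^*\nabla S + |\Ric|^2 \big) g .
\end{gather*}
Subtract, and put $\eta=\Ric-g$. Since $\Ro g=\Ric$, the gradient of $\int Q \, dV_g$ is
\[
\Gamma = 3\nabla^*\nabla \eta - 2\Ro\eta + 6\eta + 4\eta^2 - 2(\check{R}-g) + \nabla^2 S + \tfrac{1}{2}(Q - \nabla^*\nabla S) g .
\]
It vanishes at $g_0$, which is thus a critical point. Now vary in a direction $h$ and pair with a TT tensor $\tau$. The last two terms drop out, leaving the Hessian
\begin{equation} \label{hessian}
(\Gamma',\tau) = \big( \eta' , (3L+4\Ro+6)\tau \big) - 2 \big( \check{R}'-h , \tau \big) .
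\end{equation}

\subsubsection*{TT variations.}
Take $h=\tau$. Then $\eta'=\frac{1}{2}L\tau$, and
\[
2R'_{iabc} = \nabla_i\nabla_c \tau_{ab} - \nabla_i\nabla_b \tau_{ac} + \nabla_a\nabla_b \tau_{ic} - \nabla_a\nabla_c \tau_{ib} + R_{iabp}\tau_{pc} + R_{iapc}\tau_{pb} .
\]
From the definition of $\check{R}$,
\[
\tau_{ij} \check{R}'_{ij} = 2\tau_{ij} R_{jabc} R'_{iabc} - 2\tau_{ij}\tau_{bp} R_{iabc}R_{japc} - \tau_{ij}\tau_{ap} R_{iabc}R_{jpbc} .
\]
Substitute for $R'$ and integrate. The two terms beginning with $\nabla_i$ give zero, since $\tau$ is divergence-free and $R$ is parallel. The two undifferentiated terms cancel the middle term on the right. The final term equals $-\langle \tau,\Ro\tau \rangle$ by \eqref{cframe}. After an integration by parts we are left with
\[
(\check{R}',\tau) = -2\int_G R_{jabc} \nabla_a\tau_{ij} \nabla_b\tau_{ic} \, dx - (\tau,\Ro\tau) = 2\lVert \curl \tau \rVert^2 - (\tau,\Ro\tau) ,
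\]
where $(\curl \tau)_{im} = c_{bcm}\nabla_b \tau_{ic}$. Hence \eqref{hessian} says
\begin{equation} \label{exact}
2q(\tau) = \big( L\tau , (\tfrac{3}{2}L+2\Ro+3)\tau \big) - 4\lVert \curl \tau \rVert^2 + 2(\tau,\Ro\tau) + 2\lVert \tau \rVert^2 .
\end{equation}

By \eqref{cframe}, the $n$ skew matrices $(c_{bcm})_{b,c}$ are orthonormal. For each $i$, apply Bessel's inequality to the skew part of the matrix $(\nabla_b\tau_{ic})_{b,c}$. This gives
\[
|\curl \tau|^2 \leq \tfrac{1}{2} \big( |\nabla \tau|^2 - \nabla_b\tau_{ic}\nabla_c\tau_{ib} \big) .
\]
Commuting derivatives shows $\nabla_b\nabla_c\tau_{ib} = (\tau-\Ro\tau)_{ic}$, and so integration yields
\[
2\lVert \curl \tau \rVert^2 \leq \big( \tau , (\nabla^*\nabla + 1 - \Ro)\tau \big) = \big( \tau , (L+\Ro+1)\tau \big) .
\]
When we insert this bound in \eqref{exact}, all the terms without a factor of $L$ cancel. The result is \eqref{qTT}.

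\subsubsection*{Conformal variations.}
The metric $e^{2f}g_0$ has curvature tensor
\[
e^{2f} \big( R_{ijkl} - \delta_{ik}P_{jl} - \delta_{jl}P_{ik} + \delta_{il}P_{jk} + \delta_{jk}P_{il} \big) ,
\]
where $P = \nabla^2 f - df \otimes df + \tfrac{1}{2}|df|^2 I$. Its Ricci tensor is $I-(n-2)P-(\tr P)I$. Squaring these expressions, we find for that metric
\[
Q \, dV = e^{(n-4)f} \Big( 4(n-3)\tr P - (n-2)(n-6)|P|^2 - (3n-8)(\tr P)^2 \Big) dx .
\]
Replace $f$ by $tf$. The coefficients of $t^2$ in $\int e^{(n-4)tf}\tr P$, $\int |P|^2$ and $\int (\tr P)^2$ are $\lVert f \rVert^2$ times
\[
-\tfrac{1}{2}(n-6)\lambda , \qquad \lambda(\lambda-1) , \qquad \lambda^2 ,
\]
respectively, using \eqref{bochner}. They combine to give the second term of \eqref{pdef}. The first term comes from $S'=2\big( (n-1)\lambda-n \big)f$. At a critical point the second derivative depends only on the tangent vector of the path, and so $q(2fg_0)=p(\lambda)\lVert f \rVert^2$.

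\subsubsection*{The mixed term.}
For $h=2fg_0$, the curvature formula above shows that
\[
\eta' = -(n-2)\nabla^2 f , \qquad \check{R}' = -4\Ro\nabla^2 f - 4\nabla^2 f ,
\]
up to pointwise multiples of $g_0$. The tensor $L\tau$ is TT by Lemma~\ref{casimir}, and $\Ro\tau$ is trace-free. Thus \eqref{hessian} equals $\big( -4(n-2)+8 \big)(\Ro\tau,\nabla^2 f)$, which proves \eqref{qsplit}.
\end{proof}

The lemma can be checked on $SU(2)$. There $Q=3|\Ric^\circ|^2$, so that $2q(\tau)=\frac{3}{2}\lVert L\tau \rVert^2$. Since $\Ro=-1/2$ on trace-free matrices in that case, \eqref{qTT} is an equality.

\subsection*{Positivity}
From now on the rank is at least $2$. On $\T(\gamma_1,\gamma_2)$ the operator $L$ equals the number $\frac{1}{2}(\gamma_1+\gamma_2)-2$. Let $\B$ be the sum of those spaces on which this number is nonpositive, and write $\tau_\B$ for the orthogonal projection of $\tau$ onto $\B$.

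Because $5/3+5/2>4$, Lemma~\ref{gap} shows that a nonzero summand of $\B$ has $\gamma_1=0$ or $\gamma_2=0$. If $\gamma_1=0$ then its elements are left-invariant, and $\Ro=1-\gamma_2/8 \geq 1/2$ on them. The inversion $x \mapsto x^{-1}$ is an isometry of $g_0$ that exchanges left and right. Thus:
\begin{equation} \label{bad}
\text{$\B$ is spanned by left- or right-invariant eigentensors of $\Ro$ with eigenvalue $\geq \tfrac{1}{2}$.}
\end{equation}

\begin{lemma} \label{coercive}
If $h=\tau+2fg_0$, where $\tau$ is TT and $f$ is any smooth function, then
\[
q(h) \geq c \lVert h \rVert_{H^2}^2 - C \lVert \tau_\B \rVert^2 .
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{coercive}]
The form $q$ is invariant under left and right translations, and so distinct joint eigenspaces of $C_\ell$ and $C_r$ are orthogonal for it. By the elliptic estimates for $L$ and the Laplacian, it is enough to prove
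\[
q(\tau+2fg_0) \geq c \big( \lVert L\tau \rVert^2 + \lVert \tau \rVert^2 + (1+\lambda^2) \lVert f \rVert^2 \big) - C\lVert \tau_\B \rVert^2
\]
on each joint eigenspace, with uniform constants. That is, we may assume $\tau \in \T(\gamma_1,\gamma_2)$, and that either $f=0$ or else $f$ is an eigenfunction with eigenvalue $\lambda=\gamma_1=\gamma_2$.

\subsubsection*{The TT term.}
The space $\B$ is finite dimensional, and so there is nothing to prove for $\tau \in \B$. Otherwise $L>0$, and \eqref{qTT} and Lemma~\ref{gap}(b) give
\[
2q(\tau) \geq L \big( \tfrac{3}{2}L+\tfrac{1}{3} \big) \lVert \tau \rVert^2 \geq c(1+L^2) \lVert \tau \rVert^2 .
\]
The last step uses that $L$ has a smallest positive eigenvalue.

\subsubsection*{The conformal term.}
We have $p(0)=10n^2$. Every other eigenvalue satisfies $\lambda \geq 5/3$, and hence $(n-1)\lambda-n \geq (n-\frac{5}{2})(\lambda-1)$. Since $(n-\frac{5}{2})^2>(n-1)(n-4)$, it follows that
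\begin{align}
p(\lambda) & > (n-1)(n-4) \big( 10(\lambda-1)^2 - \lambda(\lambda+1) \big) \notag \\
& = (n-1)(n-4)(3\lambda-2)(3\lambda-5) \geq 0 . \label{plower}
\end{align}
Therefore $p(\lambda) \geq c(1+\lambda^2)$ on the whole spectrum.

\subsubsection*{The mixed term.}
This term vanishes if $\lambda=0$. It vanishes also if $0<\lambda<5/2$, because then $\tau=0$ by Lemma~\ref{gap}(c). So suppose $\lambda \geq 5/2$, which means $L=\lambda-2 \geq 1/2$.

The inequality $r^2 \leq \frac{1}{5}(\frac{7}{4}+2r)$ holds at $r=-1/3$ and at $r=4/5$, and hence in between. By Lemma~\ref{gap}(b) and \eqref{qTT},
\[
\lVert \Ro\tau \rVert^2 \leq \tfrac{1}{5} \big( \tau , (\tfrac{3}{2}L+2\Ro+1)\tau \big) \leq \frac{2q(\tau)}{5L} \leq \frac{4}{5} \, q(\tau) .
\]
Next, $3\lambda-2 \geq \frac{11}{5}\lambda$ and $3\lambda-5 \geq \frac{5}{3}(\lambda-1)$ in this range of $\lambda$. By \eqref{bochner} and \eqref{plower},
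\[
(n-4)^2 \lVert \nabla^2 f \rVert^2 \leq \frac{3}{11} \, p(\lambda) \lVert f \rVert^2 .
\]
Combining the last two estimates shows that
\[
4(n-4) \big| (\Ro\tau,\nabla^2 f) \big| \leq \sqrt{\frac{48}{55}} \, \Big( q(\tau) + p(\lambda)\lVert f \rVert^2 \Big) .
\]
The constant is less than $1$, and so the mixed term in \eqref{qsplit} is absorbed by the other two.
\end{proof}

\subsection*{Choice of coordinates}
We need a version of Ebin's slice theorem \cite{E70} for metrics that are close only in $C^\alpha$.

\begin{lemma} \label{gauge}
If $\lVert g-g_0 \rVert_{C^\alpha}$ is small enough, then there is a smooth diffeomorphism $\Phi$ such that $h=\Phi_*g-g_0$ has divergence-free trace-free part and satisfies $\lVert h \rVert_\infty \leq C\lVert g-g_0 \rVert_{C^\alpha}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{gauge}]
We seek $\Phi(x)=x\exp u(x)$ with $u : G \to \g$ small in $C^{1,\alpha}$. Such a map is a $C^1$ diffeomorphism, whose differential in our frame is
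\[
E = e^{-\ad u} + \frac{1-e^{-\ad u}}{\ad u} \, Du .
\]
Thus $(\Phi_*g) \circ \Phi = E^{-\dagger}gE^{-1}$, where $\dagger$ denotes the transpose. For a vector field $Y$, the matrices $\nabla Y$ and $DY$ have the same symmetric part. So the condition to be achieved is $\big( (\Phi_*g)^\circ,DY \big)=0$ for all $Y$. A change of variable gives
\begin{equation} \label{pullback}
\big( (\Phi_*g)^\circ , DY \big) = \big( H , D(Y \circ \Phi) \big) , \qquad H = (\det E) \, (E^{-\dagger}gE^{-1})^\circ E^{-\dagger} .
\end{equation}
Hence we must solve $D^*H=0$.

The matrix $H$ is a smooth function of $u$, $Du$ and $g$, and so defines a smooth map $C^{1,\alpha} \times C^\alpha \to C^\alpha$. At $(u,g)=(0,g_0)$ it vanishes, and its derivative with respect to $u$ is $-(Du+Du^\dagger)^\circ$. The operator $Ku=D^*(Du+Du^\dagger)^\circ$ is self-adjoint and strongly elliptic, with principal symbol form $|a|^2|\xi|^2+(1-\frac{2}{n})\langle a,\xi \rangle^2$. Its kernel $\mathcal{K}$ is the finite dimensional space of fields with $(Du+Du^\dagger)^\circ=0$.

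Let $K^{-1}$ be the Green operator, taken to vanish on $\mathcal{K}$. Then $K^{-1}D^*$ maps $C^\alpha$ boundedly into $C^{1,\alpha} \cap \mathcal{K}^\perp$, by Schauder theory. On the latter space, the map $u \mapsto K^{-1}D^*H$ has derivative minus the identity at $(0,g_0)$. The implicit function theorem provides $u$ with
\[
\lVert u \rVert_{C^{1,\alpha}} \leq C \lVert g-g_0 \rVert_{C^\alpha} \qquad \text{and} \qquad D^*H = Z \in \mathcal{K} .
\]
Take $Y=Z$ in \eqref{pullback}. The left side is zero, and so $(Z,Z \circ \Phi)=0$. Since $\Phi$ is near the identity and $\mathcal{K}$ is finite dimensional, we conclude $Z=0$.

Now $u$ is a $C^{1,\alpha}$ weak solution of the system $D^*H=0$. This system has smooth coefficients, and is strongly elliptic along $u$ because $u$, $Du$ and $g-g_0$ are uniformly small. Hence $u$ is smooth \cite[Chapter 6]{M66}. The bound on $h$ follows from the formula for $\Phi_*g$.
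\end{proof}

\subsection*{Completion of the proof}
The spectral hypotheses of Theorem~\ref{quant} are unaffected by a diffeomorphism. By Lemma~\ref{gauge}, we may therefore assume
\[
g=g_0+h , \qquad h=\tau+2fg_0 , \qquad \lVert h \rVert_\infty \leq C\e \leq \tfrac{1}{2} ,
\]
with $\tau$ a TT tensor.

\subsubsection*{The linear part is negligible.}
Let $\bar{\tau}=V^{-1}\int \tau \, dx$, which is the orthogonal projection of $\tau$ onto the left-invariant tensors. Equality of the volumes implies $\int \tr h \, dx=O(\lVert h \rVert^2)$. Also $g^{-1}=I-h+O(|h|^2)$ and $|d\sigma| \leq C|\nabla h|$. Hence the quantities in Theorem~\ref{sum} satisfy
\[
\frac{\tr A}{n} = 1+O(\lVert h \rVert^2) , \qquad A^\circ = -\bar{\tau}+O(\lVert h \rVert^2) , \qquad \int_G |d\sigma|_g^2 \, dx \leq C\lVert \nabla h \rVert^2 .
\]
That theorem gives
\[
0 \leq \Lambda(g)-\Lambda(g_0) \leq C\lVert h \rVert_{H^1}^2 - 4n \max_{|v|=1} \big\langle (\Ro\bar{\tau})v,v \big\rangle .
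\]
The largest eigenvalue of a trace-free symmetric matrix controls its norm, and so $|\Ro\bar{\tau}| \leq C\lVert h \rVert_{H^1}^2$. Applying the same argument to the pullback of $g$ under inversion, we get the same bound for the right-invariant part of $\tau$. In view of \eqref{bad},
\[
\lVert \tau_\B \rVert \leq C\lVert h \rVert_{H^1}^2 \leq C \lVert h \rVert \, \lVert h \rVert_{H^2} \leq C\e \lVert h \rVert_{H^2} .
\]
Lemma~\ref{coercive} now implies
\begin{equation} \label{qlower}
q(h) \geq (c-C\e^2) \lVert h \rVert_{H^2}^2 .
\end{equation}

\subsubsection*{The Taylor remainder is negligible.}
The integrand of $J(g_0+h)$ is a finite sum of terms, each a smooth function of the matrix $h$ times a monomial in $\nabla h$ and $\nabla^2 h$ containing at most four derivatives in all. Its Taylor remainder after degree two is bounded by a constant times
\[
|h| \big( |h|+|\nabla h|+|\nabla^2 h| \big)^2 + |\nabla h|^3 + |\nabla h|^2|\nabla^2 h| + |\nabla h|^4 .
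\]
An integration by parts shows $\lVert \nabla h \rVert_{L^4}^2 \leq C\lVert h \rVert_\infty \lVert \nabla^2 h \rVert$. By Cauchy--Schwarz, then, the remainder has integral at most $C\lVert h \rVert_\infty \lVert h \rVert_{H^2}^2$. Since $J$ and its first variation vanish at $g_0$, we obtain
\begin{equation} \label{taylor}
J(g) \geq q(h) - C\e \lVert h \rVert_{H^2}^2 .
\end{equation}

Finally, \eqref{Jheat} and the hypotheses on $a_0$ and $a_1$ give $J(g)=180\big( a_2(g)-a_2(g_0) \big)$. The theorem follows from \eqref{qlower} and \eqref{taylor} once $\e$ is small enough. \qed

\section{\bf Proofs of other results} \label{otherproofs}

\subsection*{Proof of Theorem~\ref{main}}
Isospectral metrics have the same values of $a_0,a_1,a_2$ and $\Lambda$. If the rank is at least $2$, then Theorem~\ref{quant} gives $\Phi_*g=g_0$.

In rank $1$ the group is $SU(2)$ or $SO(3)$, and the result is classical \cite{T73}. Indeed $n=3$, so that
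\[
0 = J(g) = \int_G \Big( 3|\Ric^\circ|^2 + \frac{5}{2}(S-3)^2 \Big) \, dV_g .
\]
Thus $g$ has the same constant curvature as $g_0$. A spherical space form whose fundamental group has order at most $2$ is a round sphere or projective space, and so $g$ is isometric to $g_0$.

\subsection*{Proof of Corollary~\ref{deform}}
Consider the set of $t$ for which $g_t$ is isometric to $g_0$. It contains $0$. It is open, by Theorem~\ref{main} applied after pulling back by an isometry. To see it is closed, suppose $t_i \to t$ and take isometries from $(G,g_0)$ to $(G,g_{t_i})$. A subsequence converges uniformly to a distance preserving map onto $(G,g_t)$, and this map is a smooth isometry by the Myers--Steenrod theorem.

\section{\bf Literature on homogeneous competitors} \label{literature}

Theorem~\ref{main} is local, but allows every metric to compete. Some global results are available when the competitors are homogeneous.

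\subsection*{Lie groups} Lauret \cite{L19} proved that the bi-invariant metric on $Sp(m)$ is determined by its spectrum among all left-invariant metrics. Gordon and Sutton \cite{GS10} showed that each naturally reductive metric on a simple group is isolated within the naturally reductive class. For upper bounds on the first nonzero eigenvalue of a left-invariant metric, including Urakawa's bound by the trace of the inverse metric, see \cite{U79} and the account in \cite{L20}.

\subsection*{Rank one symmetric spaces} Bettiol, Lauret and Piccione \cite{BLP22} showed that the spectrum distinguishes the homogeneous metrics on these spaces from one another.

\appendix

\section{\bf Small Casimir eigenvalues} \label{app}

The facts below can be found in, or computed from, the reference tables in \cite{OV90}. We assume rank at least $2$.

The representation with highest weight $\omega$ has
\[
\gamma = \frac{4\langle \omega,\omega+2\rho \rangle}{\langle \theta,\theta+2\rho \rangle} ,
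\]
where $\theta$ is the highest root and $\rho$ is half the sum of the positive roots. This quantity is superadditive on dominant weights. For the fundamental representations its values are:
\begin{align*}
2k(m-k)(m+1)/m^2 & \quad \text{for $\Lambda^k$ of $\mathfrak{su}(m)$, $m \geq 3$,} \\
k(2m+2-k)/(m+1) & \quad \text{for $\Lambda^k_0$ of $\mathfrak{sp}(m)$, $m \geq 2$,} \\
2k(m-k)/(m-2) & \quad \text{for $\Lambda^k$ of $\mathfrak{so}(m)$, $m \geq 7$,} \\
m(m-1)/\big( 4(m-2) \big) & \quad \text{for the spin representations of $\mathfrak{so}(m)$, $m \geq 7$.}
\end{align*}
For $G_2$ the two values are $2$ and $4$. The smallest values for $F_4,E_6,E_7,E_8$ are $8/3$, $26/9$, $19/6$ and $4$.

Hence every nontrivial representation has $\gamma \geq 5/3$, and the non-fundamental ones have $\gamma \geq 10/3$. The representations $\pi$ with $0<\gamma(\pi)<5/2$ are those in the table, together with the dual of the first entry and the images of the vector representation of $\mathfrak{so}(8)$ under triality.
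\[
\begin{array}{llll}
\g & \pi & \End \pi & S_0^2\g \\ \hline
\mathfrak{su}(m) & \text{standard} & 1+\g & \text{contains $\g$ once} \\
\mathfrak{sp}(m) & \text{standard} & 1+\g+\Lambda_0^2 & S^4+[2,2]+\Lambda_0^2 \\
\mathfrak{so}(m), \ m \geq 7 & \text{vector} & 1+\g+S_0^2 & \Lambda^4+[2,2]+S_0^2 \\
\mathfrak{so}(7) & \text{spin} & 1+7+21+35 & 27+35+168 \\
G_2 & 7 & 1+7+14+27 & 27+77
\end{array}
\]
Here $[2,2]$ denotes the trace-free tensors with that Young diagram, and numerals denote irreducible representations of the given dimension.

For a fixed Lie algebra, distinct representations on this list lie in distinct classes modulo the root lattice. In each row the last two columns have exactly one irreducible summand in common, and it has multiplicity one in both. Thus $\pi$ occurs exactly once in $\pi \otimes S_0^2\g$, as was needed in Lemma~\ref{gap}.

\end{document}
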